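\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{mainlemma}[equation]{Main Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{mainlemmanonumber}{Main Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\One}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Random complex zeroes as a perturbed lattice:\\ the optimal tail}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
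The zeroes of the Gaussian entire function can be matched with a lattice so
that the displacement of a lattice point is stochastically dominated by its
distance to the nearest zero plus a constant. The tail of the displacement is
therefore $\exp(-\frac{e^2}4r^4+O(r^3))$, and no matching does better. The
matching commutes with lattice shifts and is a function of the zero set, so the
displacements form a mixing random field.
\end{abstract}

\section*{Introduction}

Let $S$ be the zero set of the Gaussian entire function
\[
\psi(z)=\sum_{k\ge0}\zeta_k\frac{z^k}{\sqrt{k!}}\,,
\]
where the $\zeta_k$ are independent standard complex Gaussian variables. The
zeroes are almost surely simple, the law of $S$ is invariant under isometries
of the plane, and $S$ has the same density as the lattice $\La=\sqrt\pi\,\Z^2$;
see \cite{HKPV}. A \emph{matching} is a random bijection
$\la\mapsto\la+\xi_\la$ from $\La$ onto $S$. We ask how small the
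displacements $\xi_\la$ can be made.

One obstruction is evident. Let $H(r)$ be the probability that $\psi$ has no
zeroes in the disc $|z|\le r$. Then $\Pb(|\xi_0|>r)\ge H(r)$ for every
matching. By \cite{ST3,Ni,GN}, $\log H(r)\sim-\frac{e^2}4r^4$.

\subsubsection*{Earlier results}

Sodin and Tsirelson \cite{ST2} found a shift-invariant matching with
$\Ex\exp(\eps|\xi_0|^2)<\infty$. The best bound we know of is
\[
\Pb(|\xi_0|>r)\le\exp(-cr^4/\log r)\,,
\]
stated by Nazarov and Sodin \cite{NS} as the outcome of a modification of the
proof in \cite{ST2}. They leave open whether the logarithm can be removed, and
they ask for displacements that are weakly correlated at large distances. The
transportation by the gradient flow, studied by Nazarov, Sodin and Volberg
\cite{NSV}, is explicit but has a heavier tail, with exponent $8/5$. For a
lattice with independent perturbations, Elboim, Spinka and Yakir \cite{ESY}
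constructed an invariant matching whose tail is at most a small power of the
corresponding hole probability. The matchings of \cite{ST2} and \cite{ESY} use
randomness beyond the point set.

\subsubsection*{Main result}

We remove the logarithm and find the best constant in the exponent. In fact,
up to a bounded change of $r$, holes are the only obstruction.

\begin{maintheorem}
There are a constant $C$ and a matching $\la\mapsto\la+\xi_\la$ with the
following properties.

\noindent\textup{(a)} Each $\xi_\la$ is a measurable function of $S$, and
$\xi_\la(S)=\xi_0(S-\la)$. The field $(\xi_\la)_{\la\in\La}$ is stationary and
mixing.

\noindent\textup{(b)} For all $r\ge C$,
\[
H(r)\le\Pb(|\xi_0|>r)\le H(r-C)\,.
\]
Moreover, $\log\Pb(|\xi_0|>r)=-\frac{e^2}4r^4+O(r^3)$ as $r\to\infty$.
\end{maintheorem}

Item (a) answers the second question of \cite{NS} in a qualitative form. We
obtain no rate of mixing, and the matching is not explicit.

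\subsubsection*{The reader's guide, I (informal)}

Let $m$ be the area \emph{divided by} $\pi$, so that a cell of $\La$ has
measure $1$. For a real function $w$ put $\mu_w=m-\frac1{2\pi}\De w$, the
Laplacian being understood as a distribution. For the potential
\[
v(z)=\tfrac12|z|^2-\log|\psi(z)|\,,
\]
$\mu_v$ is the counting measure $n_\psi$ of the zeroes.

On large scales $v$ is essentially nonnegative. The probability that it
follows a prescribed large profile $w\ge0$ is at most about $e^{-I(w)}$, where
\[
I(w)=\tfrac12\int|\nabla w|^2\,dm+2\int w\,dm\,.
\]
This is a form of the rate functional of Zeitouni and Zelditch \cite{ZZ}. Ghosh
and Nishry \cite{GN} found the cheapest profile that produces a hole of radius
$r$; its cost is $\frac{e^2}4r^4$.

By the marriage theorem, displacements larger than $r$ are forced when some set
$U$ contains more lattice points than its $r$-neighbourhood contains zeroes, or
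the other way round. A hole is the case in which $U$ is one point. We have to
show that no other set, of any size or shape, gives a cheaper obstruction. This
is an isoperimetric problem, and its solution is the main step of the paper.

\subsubsection*{The reader's guide, II (more formal)}

Call $w$ \emph{admissible} if it is nonnegative, Lipschitz, compactly
supported, and $\mu_w\ge0$ (that is, $\De w\le2$).

\begin{mainlemmanonumber}
If $w$ is admissible and $I(w)<\frac{e^2}4r^4$, then every compact
$U\subset\C$ satisfies $m(U)\le\mu_w(U_{+r})$ and $\mu_w(U)\le m(U_{+r})$.
\end{mainlemmanonumber}

Sect.~1 prepares the proof and Sect.~2 contains it. In Sect.~3 we apply the
lemma in windows of radius $r^{4/3}$, with $r$ varying slowly over the plane,
and verify Hall's condition. Sect.~4 bounds the probability that a window has
too much energy. Sect.~5 makes the matching a function of $S$.

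The plan of checking Hall's condition through the potential, the use of a
Lipschitz envelope of local radii, and the fixed point argument come from
\cite{ST2}. The determinant bound in Sect.~4 is the one used by Nishry
\cite{Ni}. As in \cite{ESY}, we check Hall's condition on one side only and get
surjectivity from invariance. The last step rests on a rounding theorem of
Bowen, Kun and Sabok \cite{BKS}, which Tim\'ar \cite{Ti} applied in the same
way to Poisson matchings.

\subsubsection*{Convention}

$B(z,r)$ is a closed disc and $U_{+r}=\{z\colon\dist(z,U)\le r\}$. Positive
absolute constants are denoted by $c$ and $C$ and may change from line to line.
In our normalization, the Brunn--Minkowski inequality reads
$m(U_{+t})^{1/2}\ge m(U)^{1/2}+t$ for nonempty compact $U$.

\section{The energy and the extremal potential}

Put $D(f,g)=\frac12\int\nabla f\cdot\nabla g\,dm$ and $D(f)=D(f,f)$, so that
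$I(w)=D(w)+2\int w\,dm$. If $w$ is locally Lipschitz and $\mu_w\ge0$, then for
Lipschitz $f$ with compact support
\begin{equation}\label{parts}
\int f\,d\mu_w=\int f\,dm+D(f,w)\,.
\end{equation}
Consequently, any two admissible functions $w,\bar w$ satisfy
\begin{equation}\label{convex}
I(w)=2\int w\,d\mu_{\bar w}-D(\bar w)+D(w-\bar w)\,.
\end{equation}

Let $\om$ be the uniform probability measure on the unit circle, and let $\eta$
be the restriction of $m$ to $B(0,\sqrt e)$. The extremal profile of \cite{GN}
is
\[
w_0(z)=\tfrac12|z|^2-e\log^+|z|\quad(|z|\le\sqrt e)\,,\qquad
w_0(z)=0\quad(|z|>\sqrt e)\,.
\]
It is admissible, $\max w_0=\frac12$, and
\[
\mu_{w_0}=m+e\om-\eta\,,\qquad\int w_0\,dm=\tfrac{e^2}4-\tfrac e2\,,\qquad
D(w_0)=e-\tfrac{e^2}4\,,\qquad I(w_0)=\tfrac{e^2}4\,.
\]
Since $\mu_{w_0}$ vanishes in the open unit disc, the constant in the main
lemma cannot be increased.

We need three functions of $\de>0$:
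\begin{gather*}
V(\de)=D(w_0)-D\bigl(w_0,w_0(\cdot-\de)\bigr)\ge0\,,\qquad
M(\de)=\mu_{w_0}\bigl(B(\de,1)\bigr)\,,\\
K(\de)=\tfrac1\pi\cot\bigl(2\arcsin\tfrac\de2\bigr)\quad(\de<2)\,,\qquad
K(\de)=0\quad(\de\ge2)\,.
\end{gather*}
The function $K$ decreases on $(0,2)$, and $K(\de)\le1/(\pi\de)$.

\begin{lemma}\label{VM}
We have
\begin{align*}
V(\de)&\ge2.352\,\de-1.36\,\de^2-0.234\,\de^3&&(\de\le2)\,,\\
V(\de)&\ge0.871-0.855\,\bigl((\de+1)^2-e\bigr)^{-1/2}&&(\de\ge1.1)\,,\\
M(\de)&\ge\tfrac e\pi\arccos\tfrac\de2+\bigl(0.764-\tfrac2\pi(2-\de)\bigr)_+
&&(\de\le2)\,,\\
M(\de)&\ge0.764&&(\de\ge2)\,.
\end{align*}
\end{lemma}

\begin{proof}
Let $\nu=e\om-\eta=-\frac1{2\pi}\De w_0$. By \eqref{parts},
$V=D(w_0)-w_0*\nu$, and hence $\de V'(\de)=(\nu*\nu)(B(0,\de))$. The measure
$\om*\om$ gives this disc the mass $\frac2\pi\arcsin\frac\de2\ge\de/\pi$. Also
$\om*\eta\le m$, while the density of $\eta*\eta$ with respect to $m$ is at
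least $e-\frac{2\sqrt e}\pi|z|$. Thus
\[
V'(\de)\ge\frac{e^2}\pi-e\de-\frac{4\sqrt e}{3\pi}\de^2\,,
\]
and integration gives the first bound.

For the second, use $(w_0*\nu)(\de)\le e\int w_0(z-\de)\,d\om(z)$. Under $\om$,
the variable $x=|z-\de|^2$ has density $\pi^{-1}((x-x_-)(x_+-x))^{-1/2}$ on
$[x_-,x_+]$, where $x_\pm=(\de\pm1)^2$. The condition $w_0(z-\de)>s$ confines
$x$ to a subset of $[0,e]$ of length $l(s)=m\{w_0>s\}$. Its probability is thus
at most $\frac2\pi\sqrt{l(s)/(x_+-e)}$. By the Cauchy--Schwarz inequality,
\[
\int_0^{1/2}2\sqrt{l(s)}\,ds\le\Bigl(2\int w_0\,dm\Bigr)^{1/2}
=\sqrt{e^2/2-e}\,.
\]
It remains to note that $\frac e\pi\sqrt{e^2/2-e}<0.855$ and $D(w_0)>0.871$.

Finally, $\om(B(\de,1))=\frac1\pi\arccos\frac\de2$ for $\de\le2$. The function
$m(B(\de,1)\setminus B(0,\sqrt e))$ is nondecreasing in $\de$ and has Lipschitz
constant $2/\pi$. At $\de=2$ it equals
$1-\frac1\pi(e\alpha+\beta-2\sin\beta)>0.764$, where
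$\cos\alpha=\frac{3+e}{4\sqrt e}$ and $\cos\beta=\frac{5-e}4$.
\end{proof}

Put $a_0=0.405$. Define $\kappa(s)=\frac4{\pi s}-1.342-1.3s$ for $0<s<0.6$, and
$\kappa(s)=0$ for $s\ge0.6$. This function is nonnegative.

\begin{lemma}\label{kernel}
For $0<a\le a_0$ and $\de>0$,
\[
V(\de)/a+4M(\de)-4aK(\de)\ge4.09-\kappa(\de/a)\,.
\]
\end{lemma}

\begin{proof}
For $\de\le1.1$ the left-hand side is at least
\[
F_a(\de)=\frac{2.352\,\de-1.36\,\de^2-0.234\,\de^3}a
+\frac{4e}\pi\arccos\frac\de2-\frac{4a}{\pi\de}\,,
\]
which is concave in $\de$ and decreasing in $a$. If $s=\de/a\le0.6$, then
$\de\le0.243$. In that case the first term is at least $2.007s$, and the second
is at least $2e-1.735\,\de\ge2e-0.703s$. So
\[
F_a(\de)\ge5.436+1.3s-\frac4{\pi s}\,.
\]
This proves the claim for $s<0.6$, and gives $F_a(0.6a)>4.09$. Since
$F_a(1.1)\ge F_{a_0}(1.1)>4.5$, concavity covers $0.6a\le\de\le1.1$.

For $\de\ge1.1$ we have $4aK(\de)\le4a_0K(1.1)<0.222$. On $[1.1,2]$ the
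left-hand side is therefore at least
\[
\frac1{a_0}\Bigl(0.871-\frac{0.855}{\sqrt{(\de+1)^2-e}}\Bigr)
+\frac{4e}\pi\arccos\frac\de2+4\Bigl(0.764-\frac2\pi(2-\de)\Bigr)-0.222\,.
\]
This concave function exceeds $4.48$ at $\de=1.1$ and $4.14$ at $\de=2$. By
Lemma~\ref{VM}, its value at $\de=2$ is also a lower bound for all $\de\ge2$.
\end{proof}

\section{The main lemma}

\begin{mainlemma}\label{main}
If $w$ is admissible and $I(w)<\frac{e^2}4r^4$, then for every compact
$U\subset\C$,
\[
m(U)\le\mu_w(U_{+r})\,,\qquad\mu_w(U)\le m(U_{+r})\,.
\]
\end{mainlemma}

Replacing $w$ by $r^{-2}w(r\,\cdot)$, we may take $r=1$. Write $\mu=\mu_w$. We
assume that one of the two inequalities fails and show that
$I(w)>e^2/4=1.8472\ldots$ There are three cases. The first two use test
functions that depend only on the distance to a set, as in the method of
parallels \cite{PS}. The third includes the extremal configuration.

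\subsubsection*{Overcrowding}

Suppose that $\mu(U)>m(U_{+1})=b^2$; here $b\ge1$. Let $d=\dist(\cdot,U)$ and
$x(t)=m(U_{+t})$. The function $x$ is continuous, and $x(t)\le(b-1+t)^2$ on
$[0,1]$ by Brunn--Minkowski. In particular, $b^2-x(t)\ge1-t^2$.

Since $d^2-|z|^2$ is concave, the function $\varphi=\min(d^2,1)-1$ satisfies
$\De\varphi\le4$. By \eqref{parts} and $w\ge0$,
\begin{multline*}
2\int w\,dm\ge-D(\varphi,w)=\int\varphi\,dm-\int\varphi\,d\mu
\ge\int\varphi\,dm+b^2\\
=\int_{U_{+1}}d^2\,dm=\int_0^12t\,(b^2-x(t))\,dt\ge\frac12\,.
\end{multline*}

Next take $f=\int_0^{1/2}(b^2-x(t))^{-1}\One_{U_{+t}}\,dt$, a Lipschitz
function of $d$. We have
\begin{gather*}
D(f,w)=\int_0^{1/2}\frac{\mu(U_{+t})-x(t)}{b^2-x(t)}\,dt\ge\frac12\,,\\
D(f)=\frac12\int_{x(0)}^{x(1/2)}\frac{dx}{(b^2-x)^2}
\le\frac12\Bigl(\frac1{b-1/4}-\frac1{b^2}\Bigr)
=\frac{(b-1/2)^2}{2b^2(b-1/4)}\,.
\end{gather*}
Hence
\[
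D(w)\ge\frac{D(f,w)^2}{D(f)}\ge\frac{b^2(b-1/4)}{2(b-1/2)^2}\ge\frac{11}8\,.
\]
The last inequality is equivalent to $(b-1)(2b-1)(2b-3)\ge-\frac14$, and the
minimum of this cubic on $[1,\infty)$ is $-1/(3\sqrt3)$. Altogether
$I(w)\ge15/8>e^2/4$.

\subsubsection*{Deficit around a large set}

Suppose that $\mu(U_{+1})<m(U)=a^2$ with $a\ge a_0$. Put $\ga=\frac52$ and
\[
G(t)=\ga(1-t^2)_+\,,\qquad
\Pi(q)=\ga q-\tfrac12q^2\log(1+\ga)-\tfrac14\ga^2\min(q,1)^2\,.
\]
We first prove a one-dimensional inequality. If $h\ge0$ is Lipschitz with
bounded support, $0<T\le\infty$ and $q=\min(T,1.4)^2$, then
\begin{equation}\label{ray}
\int_0^T\bigl(h'^2+4h+G'h'+2G\bigr)\,t\,dt\ge\Pi(q)\,.
\end{equation}
Indeed, let $j(t)=\min(\ga t^2,(q-t^2)_+)$. It vanishes at both ends and
$j'\ge-2t$, so $\int4ht\,dt\ge-2\int hj'\,dt=2\int jh'\,dt$. Minimizing
pointwise over $h'$, we bound the left-hand side of \eqref{ray} from below by
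\[
\int_0^T\Bigl(2tG(t)-\frac{(j(t)-\ga t^2\One_{t<1})^2}t\Bigr)dt\,.
\]
The square vanishes for $t^2<q/(1+\ga)$. Direct integration gives $\Pi(q)$,
both for $q\le1$ and for $q\ge1$.

The function $\Pi$ is concave on $[0,1]$ and increasing on $[1,1.96]$, and
$\Pi(t_1^2)=\Pi(1)$ for $t_1=0.3770\ldots$ Define $\Psi(t)$ to be $\Pi(t^2)$ on
$[0,t_1]\cup[1,1.4]$, and extend it continuously by constants. Then $\Psi$ is
nondecreasing and $\Psi(T)\le\Pi(q)$. Further, $\Psi'(t)/t\to2\ga$ as $t\to0$,
and
\begin{gather*}
\Psi(\infty)=\Pi(1.96)>0.931\,,\\
\int_0^\infty\frac{\Psi'(t)}t\,dt
=\int_0^{t_1}\!\bigl(5-(\tfrac{25}4+2\log\tfrac72)t^2\bigr)dt
+\int_1^{1.4}\!\bigl(5-2t^2\log\tfrac72\bigr)dt>2.27\,.
\end{gather*}

Choose a finite set $Y\subset U$ with $U\subset Y_{+\eps}$, and let
$g=G(\dist(\cdot,Y))$. Then $\int g\,d\mu\le\ga a^2$, so by \eqref{parts}
\[
I(w)+\ga a^2\ge\frac12\int\bigl(|\nabla w|^2+4w+\nabla g\cdot\nabla w+2g\bigr)
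\,dm\,.
\]
Write the Voronoi cell of $y\in Y$ as
$\{y+te^{i\theta}\colon0\le t\le T(y,\theta)\}$, and apply \eqref{ray} on each
ray. If $\ell(t)$ denotes the perimeter of $Y_{+t}$, we obtain
\[
I(w)+\ga a^2\ge\frac1{2\pi}\sum_{y\in Y}\int_0^{2\pi}\Psi(T(y,\theta))\,d\theta
=\frac1{2\pi}\int_0^\infty\frac{\Psi'(t)}t\,\ell(t)\,dt\,.
\]
Here $\int_0^\eps\ell\,dt=\pi m(Y_{+\eps})\ge\pi a^2$. For $t\ge\eps$, the
Brunn--Minkowski and isoperimetric inequalities give
$\ell(t)\ge2\pi(a+t-\eps)$. As $\eps\to0$, the interval $[0,\eps]$ pays for the
term $\ga a^2$, and what remains is
\[
I(w)\ge\int_0^\infty\Psi'(t)\Bigl(1+\frac at\Bigr)dt\ge0.931+2.27\,a_0>1.85\,.
\]

\subsubsection*{Deficit around a small set}

Suppose that $\mu(U_{+1})<m(U)=a^2$ with $a\le a_0$. Let $\sigma$ be the
uniform probability measure on $U$, and let $\de$ be the distance between two
independent points with law $\sigma$. We estimate the three terms of
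\eqref{convex} for $\bar w=w_0*\sigma$.

\emph{First term.} Let $p=(\log^+\frac1{|\cdot|})*\sigma$. It vanishes outside
$U_{+1}$, has $\int p\,dm=\frac12$, and satisfies
$\frac1{2\pi}\De p\le\om*\sigma$. For $t\ge0$ the last inequality also holds
for $p_t=\min(p,t)$, a minimum of two supersolutions. Since $w\ge0$,
\[
\int w\,d(\om*\sigma)\ge-D(p_t,w)=\int p_t\,dm-\int p_t\,d\mu
\ge\frac12-\int(p-t)_+\,dm-ta^2\,.
\]
Choose $t$ and a set $E$ with $m(E)=a^2$ and
$\{p>t\}\subset E\subset\{p\ge t\}$. The right-hand side becomes
$\frac12-\int_Ep\,dm$. By the Riesz rearrangement inequality
\cite[Theorem~3.7]{LL}, $\int_Ep\,dm$ is at most its value for $E=U=B(0,a)$,
which is $a^2(\log\frac1a+\frac14)$. As $\mu_{\bar w}\ge e\,\om*\sigma$, we get
\[
2\int w\,d\mu_{\bar w}\ge e-2ea^2\bigl(\log\tfrac1a+\tfrac14\bigr)\,.
\]

\emph{Second term.} By the definition of $V$,
$D(\bar w)=e-\frac{e^2}4-\Ex V(\de)$.

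\emph{Third term.} The Lipschitz function $\phi=\One_{B(0,1)}*\sigma$ takes
values in $[0,1]$ and vanishes outside $U_{+1}$. Therefore
\[
D(\phi,\bar w-w)=\int\phi\,d\mu_{\bar w}-\int\phi\,d\mu\ge\Ex M(\de)-a^2\,.
\]
Let $\pi_\sigma$ be the Lebesgue density of the difference of our two random
points. Then
\[
D(\phi)=\frac1{2\pi}\iint\cos(\theta-\theta')\,
\pi_\sigma(e^{i\theta}-e^{i\theta'})\,d\theta\,d\theta'=\Ex K(\de)\,,
\]
because $(\theta,\theta')\mapsto e^{i\theta}-e^{i\theta'}$ covers
$\{0<|z|<2\}$ twice, with Jacobian $|\sin(\theta-\theta')|$. Expanding
$D(\bar w-w-2a\phi)\ge0$ gives
\[
D(w-\bar w)\ge4a\bigl(\Ex M(\de)-a^2\bigr)-4a^2\,\Ex K(\de)\,.
\]

Add the three estimates and apply Lemma~\ref{kernel}:
\[
\frac{I(w)-e^2/4}a\ge4.09-\Ex\kappa(\de/a)
-\Bigl[4a^2+2ea\bigl(\log\tfrac1a+\tfrac14\bigr)\Bigr]\,.
\]
The density of $s=\de/a$ is at most $2s$, so
$\Ex\kappa(\de/a)\le\int_0^{0.6}2s\kappa(s)\,ds<0.86$. The bracket increases on
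$(0,a_0]$ and is less than $3.2$ at $a_0$. The right-hand side is thus
positive, and the main lemma is proved.\qed

\section{Assigning zeroes to the lattice points}

Fix a smooth radial probability density $\chi$ (with respect to $m$) supported
in the unit disc. Let $u=v*\chi$, so that $\mu_u=n_\psi*\chi$.

Let $y\in\La$, let $r\ge2$ be an integer, and put $\rho=r^{4/3}$. Suppose that
\begin{equation}\label{bounds}
0\le u+3\log r\le\rho^2\quad\text{on }B(y,3\rho)\,.
\end{equation}
On this disc define
\[
w_{y,r}(z)=\min\bigl(u(z)+3\log r,\ (2\rho-|z-y|)_+^2\bigr)\,,
\]
and extend it by zero. Both functions under the minimum have Laplacian at most
$2$, so $w_{y,r}$ is admissible. On $B(y,\rho)$ it differs from $u$ by a
constant. We call the pair $(y,r)$ \emph{regular} if \eqref{bounds} holds and
$I(w_{y,r})<\frac{e^2}4r^4$.

\begin{theorem}\label{det}
There is an integer $R_0$ with the following property. Let
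$R\colon\C\to[R_0,\infty)$ be such that $R^3$ is $1$-Lipschitz. Assume that
$(y,r)$ is regular for all $y\in\La$ and all integers $r\ge R(y)$. Then there
is an injection $\La\to S$ that moves each $\la$ by at most $R(\la)+11$.
\end{theorem}

\begin{proof}
We take $R_0$ large. Since $|R(z)-R(x)|\le|z-x|/R(x)^2$, the function $R$
differs from $R(x)$ by at most $1$ on the disc $B_x=B(x,\frac12R(x)^{4/3})$.
Put $r_x=\lceil R(x)\rceil+1$. Regularity at a lattice point nearest to $x$
provides an admissible function $w_x$ with
\begin{equation}\label{window}
\nabla w_x=\nabla u\ \text{ on }B_x\,,\qquad I(w_x)<\tfrac{e^2}4r_x^4\,.
\end{equation}

Let $A\subset\La$ be finite, and let $N$ be the union of the open discs
$\{|z-\la|<R(\la)+10\}$, $\la\in A$. We shall show that $\#A\le\mu_u(N)$. Since
$\mu_u(N)\le n_\psi(N_{+1})$ and each lattice point has finitely many possible
partners, M.~Hall's marriage theorem then gives the injection.

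Put
\[
d=\dist(\cdot,\C\setminus N)\,,\qquad U=\{d\ge R+5\}\,,\qquad
O=N\setminus U\,.
\]
The set $U$ contains the lattice cells centred at the points of $A$, so
$m(U)\ge\#A$. The open set $O$ is thick in the following sense:
\begin{quote}
$(*)$ for $z\in O$, the component of $O$ containing $z$ contains a disc of
radius $R(z)/4$, which lies in $B(z,R(z))$ and on which $d\ge R(z)/4$.
\end{quote}
To see this, move from $z$ along a segment until $d=R(z)/2$. If $d(z)$ is
larger than this value, go towards a nearest point of $\C\setminus N$. If it is
smaller, go towards the centre of one of the discs of $N$ containing $z$. The
segment stays in $O$ and has length at most $R(z)/2+5$. Its endpoint is the
centre of the required disc.

By $(*)$, $O$ has finitely many components $O_i$. Call $O_i$ \emph{short} if
$O_i\subset B_x$ for some $x\in O_i$, and \emph{long} otherwise. Define a
Lipschitz function $f$ by $f=1$ on $U$, $f=0$ outside $N$, and
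\[
f=\min\bigl(1,(d-1)_+\bigr)\ \text{ on short }O_i\,,\qquad
f=\Bigl(\frac d{R+5}\Bigr)^2\ \text{ on long }O_i\,.
\]
By \eqref{parts},
\[
\mu_u(N)\ge\int f\,d\mu_u=m(U)+\sum_iJ_i\,,\qquad
J_i=\int_{O_i}\bigl(f+\tfrac12\nabla f\cdot\nabla u\bigr)\,dm\,.
\]
It suffices to prove that every $J_i$ is nonnegative.

\emph{Short components.} Let $O_i\subset B_x$, $w=w_x$ and $r=r_x$. The field
$\One_{O_i}\nabla f$ is supported in the compact set $O_i\cap\{1\le d\le2\}$,
and is locally a gradient. Hence it equals $\nabla g$ for a Lipschitz function
$g$ on $\C$ with $g=f$ on $O_i$. The function $g$ is constant on the segment
from any point outside $O_i$ to a nearest point of $\partial O_i$. So it takes
only the values $0$ and $1$ outside $O_i$, and it is constant outside $B_x$.

Let $U_i=\{g=1\}\setminus O_i$. A boundary point of $U_i$ lies on
$\partial O_i$ and has $d=R+5\ge r+2$. In the open disc of radius $r$ around
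such a point, $d>2$ and so $\nabla g=0$. Thus $g=1$ on $(U_i)_{+r}$.

If $g=0$ near infinity, then $U_i$ is compact. By \eqref{window} and the first
inequality of Main Lemma~\ref{main},
\[
m(U_i)+J_i=\int g\,d\mu_w\ge\mu_w\bigl((U_i)_{+r}\bigr)\ge m(U_i)\,.
\]
If $g=1$ near infinity, then the support $W$ of $1-g$ is compact, and $W_{+r}$
meets $U_i$ in a null set. By the second inequality of the main lemma,
\[
m(\C\setminus U_i)-J_i=\int(1-g)\,d\mu_w\le\mu_w(W)\le m(W_{+r})
\le m(\C\setminus U_i)\,.
\]
In both cases $J_i\ge0$.

\emph{Long components.} Here $|\nabla f|\le4\sqrt f/R$, so
\[
J_i\ge\frac12\int_{O_i}f\,dm-2\int_{O_i}\frac{|\nabla u|^2}{R^2}\,dm\,.
\]
By Vitali's lemma we can cover $O_i$ by discs $B_{x_j}$, $x_j\in O_i$, such
that the concentric discs $\frac15B_{x_j}$ are disjoint. Write $R_j=R(x_j)$. By
\eqref{window}, the disc $B_{x_j}$ contributes at most $CR_j^2$ to the second
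integral.

On the other hand, $O_i$ is connected and leaves $B_{x_j}$. So it meets each
circle $|z-x_j|=5kR_j$ with integer $1\le k\le R_j^{1/3}/100$. Applying $(*)$
at one point of each circle, we find disjoint discs in $O_i\cap\frac15B_{x_j}$
on which $f\ge1/25$. Thus $\frac15B_{x_j}$ contributes at least $cR_j^{7/3}$ to
the first integral. For large $R_0$ this yields $J_i\ge0$.
\end{proof}

\section{Probabilistic estimates}

The maps $\psi(z)\mapsto\psi(z+y)e^{-z\bar y-|y|^2/2}$ preserve the law of
$\psi$ and shift $v$ by $y$. In particular, $v$ is stationary. Put
$\psi^*(z)=\psi(z)e^{-|z|^2/2}$, so that $|\psi^*|=e^{-v}$, and write
$\cE(\nu)=\iint\log\frac1{|x-y|}\,d\nu(x)\,d\nu(y)$.

\begin{lemma}\label{ldp}
Let $n\ge2$ be an integer, $B=B(0,\sqrt n)$ and $t>0$. Outside an event of
probability at most $e^{-t}$, all measures $\nu$ on $B$ with $\nu(B)=n$ and
$0\le\nu\le n^2m$ satisfy
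\[
\int\Bigl(2v-\frac{|v|}n\Bigr)d\nu\le\cE(\nu-m|_B)+t+Cn\log n\,.
\]
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_n$ be distinct points. The covariance matrix of the vector
$(\psi^*(z_j))$ dominates that of its part involving only
$\zeta_0,\dots,\zeta_{n-1}$. By Vandermonde's formula, its determinant is at
least
\[
\Theta(z_1,\dots,z_n)=\prod_{i\ne j}|z_i-z_j|\,\prod_je^{-|z_j|^2}
\Big/\prod_{k<n}k!\,.
\]
So the density of the vector with respect to $m^{\otimes n}$ is at most
$1/\Theta$. The function
$h(\zeta)=\frac1{4n}|\zeta|^{-2}e^{-|\log|\zeta||/n}$ has $\int h\,dm=1$.
Consequently the random variable
\[
Z=\int_{B^n}\Theta\,\prod_jh(\psi^*(z_j))\,d(m/n)^{\otimes n}
\]
has $\Ex Z\le1$, and $\log Z\le t$ outside an event of probability at most
$e^{-t}$.

Given $\nu$, use $(m/n)^{\otimes n}\ge n^{-2n}(\nu/n)^{\otimes n}$ and Jensen's
inequality. Since $\cE(\nu)\ge-n^2\log(2\sqrt n)$, we get
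\[
\log Z\ge\int\Bigl(2v-\frac{|v|}n\Bigr)d\nu-\cE(\nu)-\int|z|^2d\nu
-\sum_{k<n}\log k!-Cn\log n\,.
\]
The logarithmic potential of $m|_B$ equals a constant minus $\frac12|z|^2$ on
$B$. Hence
\[
\cE(\nu)+\int|z|^2d\nu=\cE(\nu-m|_B)+\tfrac34n^2-\tfrac12n^2\log n\,.
\]
By Stirling's formula,
$\sum_{k<n}\log k!=\frac12n^2\log n-\frac34n^2+O(n\log n)$, and the lemma
follows.
\end{proof}

\begin{lemma}\label{reg}
For large $r$, the pair $(y,r)$ fails to be regular with probability at most
$2\exp(-\frac{e^2}4r^4+r^3)$.
\end{lemma}

\begin{proof}
We may take $y=0$. Let $n=\lceil16\rho^2\rceil$, which is of order $r^{8/3}$.
Put $B=B(0,\sqrt n)$, $L=3\log r$ and $t=\frac{e^2}4r^4-r^3$.

The sub-mean value inequality for the shifts of $\psi$ gives
$|\psi^*(z)|^2\le e\int_{B(z,1)}|\psi^*|^2dm$. So the maximum of $|\psi^*|^2$
on a unit disc is at most $4eX$, where $X$ is the average of $|\psi^*|^2$ over
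the concentric disc of radius $2$. By Jensen's inequality, $\Ex e^{X/2}\le2$.
Covering $B$ by unit discs, we see that $v+L\ge0$ on $B$ outside an event of
probability at most $Cne^{-cr^6}\le e^{-t}$.

Discard this event and the one from Lemma~\ref{ldp}. Then $|v|\le(v+L)+L$ on
$B$, and every $\nu$ as in that lemma satisfies
\begin{equation}\label{ldp2}
\Bigl(2-\frac1n\Bigr)\int(v+L)\,d\nu\le\cE(\nu-m|_B)+t+Cn\log n\,.
\end{equation}

For $z\in B(0,3\rho)$, take $\nu=m|_{B\setminus B(z,r)}+r^2\chi(\cdot-z)\,m$.
Then $\cE(\nu-m|_B)\le Cr^4\log r$, and \eqref{ldp2} gives
$0\le u(z)+L\le Cr^2\log r\le\rho^2$. This is \eqref{bounds}.

Now let $w=w_{0,r}$, and let $\nu$ be the restriction of
$\mu_{w*\chi}=\mu_w*\chi$ to $B$. It has mass $n$ and density at most $Cn$, and
$\cE(\nu-m|_B)=D(w*\chi)\le D(w)$. Since $v+L\ge0$ on $B$,
\[
\int(v+L)\,d\nu\ge\int_{B(0,2\rho)}(u+L)\,d\mu_w\ge\int w\,d\mu_w
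=\tfrac12\bigl(I(w)+D(w)\bigr)\,.
\]
Insert this in \eqref{ldp2} and use $D(w)\le I(w)$. We obtain
$(1-\frac1n)I(w)\le t+Cn\log n$. Both $n\log n$ and $r^4/n$ are $o(r^3)$, so
$I(w)<\frac{e^2}4r^4$.
\end{proof}

Let $k(y)$ be the least integer $k\ge R_0$ such that $(y,r)$ is regular for all
$r\ge k$. Define $R$ by
\[
R(z)^3=\max\Bigl(R_0^3,\ \sup_{y\in\La}\bigl(k(y)^3-|z-y|\bigr)\Bigr)\,.
\]
By Lemma~\ref{reg}, $\Pb(k(y)>s)\le\exp(-\frac{e^2}4s^4+Cs^3)$ for large $s$.
We apply this with $s^3=r^3+|y|$, for which $s^4\ge r^4+r|y|$, and sum over
$y$. For large $r$ we get
\begin{equation}\label{tail}
\Pb(R(0)>r)\le\exp\bigl(-\tfrac{e^2}4r^4+Cr^3\bigr)\,.
\end{equation}
In particular, $R$ is almost surely finite, and it satisfies the hypotheses of
Theorem~\ref{det}.

For comparison we need the known lower bound for the hole probability
\cite{Ni,GN}, whose short proof we recall.

\begin{lemma}\label{hole}
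$H(r)\ge\exp(-\frac{e^2}4r^4-Cr^2\log r)$ for $r\ge2$.
\end{lemma}

\begin{proof}
Put $x=er^2$, so that $r^k/\sqrt{k!}\le(x/k)^{k/2}\le e^{-(k-x)/2}$. There are
no zeroes in $B(0,r)$ if the following independent events occur:
\[
|\zeta_0|>7\,,\qquad|\zeta_k|\le x^{-1}(k/x)^{k/2}\quad(1\le k\le x)\,,\qquad
\sum_{k>x}|\zeta_k|e^{-(k-x)/2}\le6\,.
\]
The first and the last have probabilities bounded below. The others have
probabilities at least $\frac12x^{-2}(k/x)^k$, and
$\sum_{k\le x}k\log(x/k)=\frac14x^2+O(x)$.
\end{proof}

\section{Removing the extra randomness}

The shifts at the beginning of Sect.~4 are unitary operators on the Fock space,
and they tend weakly to zero as $y\to\infty$. The corresponding Gaussian action
is therefore mixing, and so are $v$ and $S$.

We claim that $u$, and with it $R$, is a function of $S$. Let
$\chi_T=T^{-2}\chi(\cdot/T)$. The difference $u-v*\chi_T$ is the convolution of
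$n_\psi-m$ with the logarithmic potential of $\chi-\chi_T$, which has compact
support. So this difference is determined by $S$. By mixing, $(v*\chi_T)(z)$
tends in $L^2$ to the constant $\Ex v(0)$ as $T\to\infty$, and the claim
follows.

Consider measurable weights $\tau(S;\la,z)\ge0$, where $\la\in\La$ and
$z\in S$, such that almost surely
\[
\sum_z\tau(\la,z)=1\,,\qquad\sum_\la\tau(\la,z)\le1\,,\qquad
\tau(\la,z)=0\ \text{ if }|z-\la|>R(\la)+11\,.
\]
Such weights exist. Indeed, the injections given by Theorem~\ref{det} form a
nonempty compact subset of a product of finite sets, and the lexicographically
first of them depends measurably on $S$. The set of all such weights is convex.
It is weak-$*$ compact in $L^\infty$, because the sum over $z$ has finitely
many terms. Lattice shifts act on it by commuting continuous affine maps. The
Markov--Kakutani theorem gives weights with
$\tau(S-y;\la-y,z-y)=\tau(S;\la,z)$ for all $y\in\La$.

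Let $Q$ be the lattice cell centred at $0$. By invariance,
\[
\Ex\sum_{z\in S\cap Q}\sum_\la\tau(\la,z)=\Ex\sum_z\tau(0,z)=1
=\Ex\,\#(S\cap Q)\,.
\]
So almost surely $\sum_\la\tau(\la,z)=1$ for all $z\in S$. Thus $\tau$ is a
\emph{perfect fractional matching}: the weights at each vertex add up to $1$.
We round it by the following result. A \emph{graphing} is a locally countable
Borel graph on a standard probability space whose connectedness relation
preserves the measure.

\begin{theorem}[{\cite[Theorem~1.1]{BKS}}]\label{bks}
A hyperfinite one-ended bipartite graphing that carries an everywhere positive
measurable perfect fractional matching has a measurable perfect matching
\textup{(}defined almost everywhere\textup{)}.
\end{theorem}

Average $\tau$ over a lattice point and its four neighbours:
\[
\tau'(\la,z)=\frac15\sum_{|\la'-\la|\le\sqrt\pi}\tau(\la',z)\,.
\]
This is again an invariant perfect fractional matching. Let $\Gamma(S)$ be the
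bipartite graph on $\La\sqcup S$ whose edges are the pairs with $\tau'>0$. An
edge at $\la$ has length at most $R(\la)+13$. Since $R(z)=O(|z|^{1/3})$, the
graph is locally finite.

Any two adjacent lattice points have a common neighbour in $\Gamma(S)$, and
every zero has a neighbour. So $\Gamma(S)$ is connected. Deleting finitely many
vertices destroys only finitely many of these connections. As the square grid
has one end, so does $\Gamma(S)$.

Now take the pairs $(S,z)$ with $z\in\La\sqcup S$, modulo simultaneous lattice
shifts. Represent them by $z\in Q$, and give them the measure
$\frac12\Pb\otimes(\text{counting})$, which has total mass $1$. Almost surely
$S$ has no period in $\La$. Hence the graphs $\Gamma(S)$ define a bipartite
graphing whose components are copies of them. It is hyperfinite, because its
connectedness relation is a finite-to-one extension of the orbit relation of a
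measure preserving action of $\Z^2$ \cite{OW}.

Theorem~\ref{bks} gives a perfect matching of $\Gamma(S)$ that depends
measurably on $S$ and commutes with lattice shifts. Denote the partner of $\la$
by $\la+\xi_\la$. Item (a) of the main theorem follows, since a factor of a
mixing system is mixing.

Finally, $|\xi_0|\le R(0)+13$. By \eqref{tail} and Lemma~\ref{hole}, for large
$r$,
\[
e^{-\frac{e^2}4r^4-Cr^2\log r}\le H(r)\le\Pb(|\xi_0|>r)
\le e^{-\frac{e^2}4r^4+Cr^3}\,.
\]
Increasing $r$ by $C_1$ lowers the last exponent by about $e^2C_1r^3$. So there
are $C_1$ and $r_1$ such that $\Pb(|\xi_0|>r+C_1)\le H(r)$ for $r\ge r_1$.
Since $H$ is nonincreasing, item (b) holds with $C=C_1+r_1$. The main theorem
is proved.\qed

\end{document}
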